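\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\lec}{\lesssim}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\title[2d Zakharov system at the endpoint regularity]{Outgoing decomposition and global solutions of the two-dimensional Zakharov system at the endpoint regularity}
\author{Claude}
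\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Zakharov system on $\R^2$ is studied in $L^2\times H^{-1/2}\times H^{-3/2}$, the endpoint space of the local theory. We prove global well-posedness below the ground state mass, without symmetry, under a condition which restricts only the high frequencies of the data near spatial infinity. All compactly supported data in the endpoint space are allowed. For arbitrary mass, we show that blow-up from such data concentrates at least the mass of the ground state.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the Cauchy problem for the Zakharov system in the plane,
\begin{equation}\label{Z}
\left\{\begin{aligned}
i\partial_tu+\Delta u&=nu, && u:\R\times\R^2\to\mathbb{C},\\
\partial_t^2n-\Delta n&=\Delta|u|^2, && n:\R\times\R^2\to\R,\\
(u,n,\partial_tn)|_{t=0}&=(u_0,n_0,n_1),
\end{aligned}\right.
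\end{equation}
which describes Langmuir waves in a plasma \cite{Z}. Smooth solutions conserve the mass $\|u\|_2^2$ and the Hamiltonian
\[
\|\nabla u\|_2^2+\tfrac12\|n\|_2^2+\tfrac12\||\nabla|^{-1}\partial_tn\|_2^2+\int n|u|^2 .
\]
Let $Q$ be the ground state of $\Delta Q-Q+Q^3=0$. By Weinstein's inequality \cite{We}
\begin{equation}\label{GN}
\|g\|_4^4\le 2\|Q\|_2^{-2}\|g\|_2^2\|\nabla g\|_2^2,
\end{equation}
the Hamiltonian is coercive when $\|u_0\|_2<\|Q\|_2$, and finite energy solutions are then global \cite{BC,GM}. Glangetas and Merle \cite{GM} constructed blow-up solutions with mass arbitrarily close to this threshold.

The local theory reaches a full derivative below the energy for $u$. Bejenaru, Herr, Holmer and Tataru \cite{BHHT} proved local well-posedness in
\[
\mathcal H:=L^2\times H^{-1/2}\times H^{-3/2},
\]
and showed that the flow map is not $C^2$ in any rougher Sobolev space. In one dimension the corresponding solutions are global \cite{CHT}. In two dimensions the global theory has stayed far from $\mathcal H$. For $u_0\in H^s$ and finite energy wave data, the $I$-method of \cite{CKSTT} gave $s>\frac34$ (Fang, Pecher and Zhong \cite{FPZ}), then $s>\frac23$ (Pecher \cite{P}), and then $s>\frac9{14}$ (Kishimoto \cite{K}). The last two papers also admit $n_0\in H^r$ for some $r<0$, down to $r\approx-0.30$ in \cite{K}. On tori, Wang \cite{Wa} recently reached $s>\frac12$. To our knowledge, all known global results in two dimensions require more than half a derivative of $u_0$.

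We show that no local regularity beyond $\mathcal H$ is needed. Let $\zeta_A$ and $P_{>A}$ be smooth cutoffs to $|x|\ge A$ and to $|\xi|\ge A$. Our only assumption is that
\begin{equation}\label{H}
\sup_{A\ge1}\,A^{1/2}\big\|P_{>A}\big(\zeta_A\,(u_0,n_0,n_1)\big)\big\|_{\mathcal H}<\infty .
\end{equation}
It holds for every compactly supported element of $\mathcal H$, and more generally for every element of
\[
\LR{x}^{-1/2}\mathcal H+\big(H^{1/2}\times L^2\times H^{-1}\big).
\]

\begin{thm}\label{main}
Let $(u_0,n_0,n_1)\in\mathcal H$ satisfy \eqref{H} and $\|u_0\|_2<\|Q\|_2$. Then \eqref{Z} has a global solution in $C(\R;\mathcal H)$. On each compact time interval it is unique in the class of \cite{BHHT}, and the flow map is Lipschitz in an $\mathcal H$-neighborhood of the datum.
\end{thm}

By mass conservation and time reversal, Theorem~\ref{main} follows from the next result, in which the mass is arbitrary.

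\begin{thm}\label{conc}
Let $(u_0,n_0,n_1)\in\mathcal H$ satisfy \eqref{H}, and suppose that the maximal existence time $T^*$ is finite. Then, for every $r>0$,
\[
\limsup_{t\uparrow T^*}\ \sup_{y\in\R^2}\int_{|x-y|<r}|u(t,x)|^2\,dx\ge\|Q\|_2^2 .
\]
\end{thm}

\begin{rem}
(i) The space $\mathcal H$ is the endpoint of the local theory. The constant $\|Q\|_2$ cannot be increased, since the solutions of \cite{GM} satisfy \eqref{H}.

(ii) On tori, arbitrarily small data in $H^s\times L^2\times H^{-1}$ can blow up when $s<\frac12$ \cite{Wa}. The analogue of Theorem~\ref{main} therefore fails there.

(iii) For the cubic NLS, Blue and Colliander \cite{BlC} passed from $H^s$ to weighted $L^2$ data by the pseudoconformal symmetry. The system \eqref{Z} has no such symmetry.

(iv) We have not been able to remove \eqref{H}, so the case of arbitrary data in $\mathcal H$ is left open. We obtain no growth rate for the norms. Theorem~\ref{main} contains the global existence statement of \cite{K} on $\R^2$ for $r=0$; for $r<0$ it requires some decay of the wave data.
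\end{rem}

The proof has three parts. First, at positive times $u$ is the sum of a free wave $z$, whose frequency $K$ part lies at distance $\gtrsim K$ from the origin, and a remainder $w$ with almost half a derivative. The wave $z$ has infinite energy, and we must show that it cannot pass this energy to the rest of the solution.

Second, as long as $(w,n)$ has energy at most $\e^2R^2$, the solution is small outside a ball of radius $\sim R$. Since $u$ has infinite speed of propagation, spatial cutoffs alone do not give this. We find by averaging a moving line on which $u$ has a small trace, and solve a Dirichlet problem on its far side. The linear estimate is of the type used in \cite{RSZ,HM,ET}.

Third, we replace the operator $I$ and its multilinear corrections by the resolvent of $-\Delta+n(t)$. The derivative of the resulting energy is explicit and has few terms. Resolvents were used to build conservation laws for integrable equations by Killip, Vi\c san and Zhang \cite{KVZ}. Removing a free wave from the kinetic energy, but not from the potential energy, is an idea from the random data theory; see \cite{BT,KMV}.

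The article is arranged as follows. Section~2 contains the function spaces and the basic estimates. In Section~3 we extract the outgoing wave and define the modified energy. Section~4 proves the almost conservation law and Theorem~\ref{conc}. The half-plane estimate is proved in the Appendix.

\section{Function spaces and preliminary lemmas}

\begin{defn}[Cutoffs]
Fix a radial $\eta\in C_0^\infty(\{|x|<2\})$ with $0\le\eta\le1$ and $\eta=1$ on $\{|x|\le1\}$. Put
\[
P_{\le K}=\eta(D/K),\quad P_{>K}=1-P_{\le K},\quad \zeta_A=1-\eta(x/A),\quad\Gamma_A=P_{>A}\zeta_A .
\]
For dyadic $K\ge2$ let $P_K=P_{\le K}-P_{\le K/2}$, and let $P_1=P_{\le1}$. Sums over frequencies are dyadic.
\end{defn}

\begin{defn}[Function spaces]
Write $\cL=i\partial_t+\Delta$, $\Box=\partial_t^2-\Delta$, $\bn=(n,n_t)$ and $\bH=H^{-1/2}\times H^{-3/2}$. Define
\[
\|u\|_{X^b}=\|\LR{\tau+|\xi|^2}^b\tilde u\|_2,\qquad
\|v\|_{Y^{\ell,b}}=\|\LR{\xi}^\ell\LR{|\tau|-|\xi|}^b\tilde v\|_2 ,
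\]
and $Y^b=Y^{-1/2,b}$, $\bY^b=Y^b\times Y^{-3/2,b}$. The symbols $X,Y,\bY$ without exponent refer to $b=\frac37$. Restriction norms on a time interval $J$ or a spacetime region $\Omega$ are written $X^b(J)$, $X^b(\Omega)$, and so on. Finally,
\[
\cT(v,u_1,u_2)=\iint v\,u_1\overline{u_2}\,dx\,dt .
\]
\end{defn}

We use the standard properties of these spaces \cite{GTV}. For $0<b<\frac12$, an interval $J$ of bounded length and $t'\in J$,
\begin{equation}\label{lin}
\begin{aligned}
\|u\|_{X^{1-b}(J)}&\lec\|u(t')\|_2+\|\cL u\|_{X^{-b}(J)},\\
\|\bn\|_{\bY^{1-b}(J)}&\lec\|\bn(t')\|_{\bH}+\|\Box n\|_{Y^{-3/2,-b}(J)} .
\end{aligned}
\end{equation}
The left sides control the norms in $L^\infty_t(L^2\times\bH)$ and the norms of $1_J(u,\bn)$ in $X^b\times\bY^b$. If only the latter norms are estimated, the source terms gain a positive power of $|J|$. For $|b|<\frac12$, multiplication by $1_J$ is bounded and is strongly continuous in the endpoints of $J$.

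Let $\chi(x)$ be smooth and bounded with all its derivatives. Multiplication by $\chi$ is bounded on $Y^{\ell,b}$ for $|b|\le1$, because $[\LR D,\chi]$ has order zero. Moreover $P_{>K}\chi P_{\le K/4}$ has norm $O(K^{-100})$ from $H^{-10}$ to $H^{10}$, and hence on all spaces used below. Errors of this size are called \emph{negligible}. We also note that
\begin{equation}\label{cut}
\Box(\chi n)=\Delta(\chi|u|^2)-[\Delta,\chi](n+|u|^2).
\end{equation}

\begin{lem}[\cite{BHHT}, Propositions 4.2--4.4]\label{BH}
{\rm(i)} $|\cT(v,u_1,u_2)|\lec\|v\|_Y\|u_1\|_X\|u_2\|_X$.

{\rm(ii)} Let $v,u_1,u_2$ have unit $L^2_{t,x}$ norm, dyadic frequencies $K_0,K_1,K_2$ and dyadic modulations $L_0,L_1,L_2$. Then
\[
\|u_1\overline{u_2}\|_2\lec(L_1L_2)^{1/2},\qquad
\|vu_1\|_2\lec\min(1,K_0/K_1)^{1/2}(L_0L_1)^{1/2}.
\]

{\rm(iii)} Assume in addition that $64\le K_0\lec K_1\sim K_2$ and $L_j\lec K_1^2$. Suppose that $u_1,u_2$ have frequencies in a pair of sectors of the angular Whitney decomposition of \cite{BHHT}, of aperture and separation $\sim A^{-1}$, where $64\le A\ll K_1$. Then
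\[
|\cT(v,u_1,u_2)|\lec A^{1/2}K_1^{-1}(L_0L_1L_2)^{1/2}.
\]
\end{lem}

In \cite{BHHT}, (i) is stated with exponent $\frac5{12}<\frac37$ and $\ell^1$ summation in the modulation. Rough products are defined by (i). By mollification, they are local in $(t,x)$, and smooth cutoffs can be moved between their factors.

By \cite[Theorem 1.1]{BHHT} and \eqref{lin}, each datum in $\mathcal H$ has a maximal solution on $[0,T^*)$, which lies in $X^{4/7}\times\bY^{4/7}$ on compact subintervals. The mass is conserved, the flow is locally Lipschitz, and $\|\bn(t)\|_{\bH}$ is unbounded if $T^*<\infty$. Differentiating the equations in $x$ and using (i) shows that smoothness persists.

From now on $\alpha=0.499$. For a large absolute constant $\Lambda$, we call a triple $(K_0,K_1,K_2)$ \emph{balanced} if $K_{\max}\le\Lambda K_{\min}$.

\begin{lem}\label{unb}
There is $b\in(\frac37,\frac12)$ such that, for unbalanced triples,
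\[
|\cT(P_{K_0}v,P_{K_1}u_1,P_{K_2}u_2)|\lec K_{\max}^{-\alpha}(\log 2K_{\max})^{-3}\|v\|_{Y^b}\|u_1\|_{X^b}\|u_2\|_{X^b}.
\]
In particular, the unbalanced triples with $K_{\max}\gtrsim K$ contribute $O(K^{-\alpha})$ in total.
\end{lem}

\begin{proof}
Put $K=K_{\max}$. For functions as in Lemma~\ref{BH}(ii) we claim that
\begin{equation}\label{LW}
|\cT|\lec(KK_0)^{-1/2}(L_0L_1L_2)^{1/2}.
\end{equation}
By (ii) we always have $|\cT|\lec(L_{\rm med}L_{\min})^{1/2}$. This proves \eqref{LW} if $L_{\max}\gtrsim KK_0$, which is forced when $K_1\gg K_2$ or $K_2\gg K_1$. So let $K_0\ll K_1\sim K_2$ and $L_{\max}\ll KK_0$. If $K_0\lec1$, use the second estimate in (ii). Otherwise $||\xi_1|-|\xi_2||\ll K_0\sim|\xi_1-\xi_2|$, so the angle between $\xi_1$ and $\xi_2$ is $\sim K_0/K$. Now (iii) with $A\sim K/K_0$ and the Cauchy--Schwarz inequality in the sectors give \eqref{LW}.

By (i) we also have $|\cT|\lec K_0^{-1/2}(L_0L_1L_2)^{3/7}$. Take the geometric mean with weight $0.999$ on \eqref{LW}, and sum over the modulations.
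\end{proof}

This value of $b$ is fixed for the rest of the paper. Balanced triples are restricted instead by their geometry in physical space.

\begin{lem}\label{geo}
There is $c_0\in(0,1)$ with the following property. Let $(K_0,K_1,K_2)$ be balanced, $K=K_{\max}>\Lambda$, $t\ge0$ and $\rho\ge1$. Suppose that two of $v,f_1,f_2$ are supported in $\{|x|\le\rho\}$. Suppose also that either
\begin{enumerate}
\item[(a)] the third is supported in $\{|x|\ge\rho/c_0\}$, or
\item[(b)] $\rho\le c_0tK$.
\end{enumerate}
Then
\[
\Big|\int P_{K_0}v\;e^{it\Delta}P_{K_1}f_1\;\overline{e^{it\Delta}P_{K_2}f_2}\,dx\Big|\lec K^{-100}\|v\|_{H^{-1}}\|f_1\|_2\|f_2\|_2 .
\]
The projections may be composed with multipliers whose symbols are of order zero.
\end{lem}

\begin{proof}
The kernel of this form, at $y=(y_0,y_1,y_2)$, is an oscillatory integral in $(\xi_1,\xi_2)$ with phase
\[
\Phi=(y_0-y_1)\cdot\xi_1-(y_0-y_2)\cdot\xi_2-t|\xi_1|^2+t|\xi_2|^2 .
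\]
On the support of the amplitude, $|\xi_1|\sim|\xi_2|\sim|\xi_1-\xi_2|\sim K$. The sides of the triangle $y_0y_1y_2$ differ from $2t|\xi_1|$, $2t|\xi_2|$, $2t|\xi_1-\xi_2|$ by at most $2|\nabla\Phi|$. Within distance $1$ of the supports, one side is $O(\rho)$. Hence
\[
tK\lec\rho+|\nabla\Phi|,\qquad |y|\lec\rho+tK+|\nabla\Phi| .
\]
For small $c_0$, either hypothesis gives $|\nabla\Phi|\gtrsim1+|y|+tK$. Since $|\nabla^2\Phi|\lec t$, each integration by parts gains $(K\LR y)^{-1}$. Thus the kernel and its $y_0$-gradient are $O((K\LR y)^{-200})$.
\end{proof}

The bound can be integrated in time, since $X\subset L^3_tL^2_x$ and $Y\subset L^3_tH^{-1/2}_x$.

The last lemma is proved in the Appendix. For a function $g(t,x_2)$ put
\[
\|g\|_{B}=\|\LR{\tau+\xi_2^2}^{1/4}\tilde g\|_2 .
\]

\begin{lem}\label{half}
{\rm(i)} For $b'>\frac12$, $\sup_a\|u|_{x_1=a}\|_B\lec\|u\|_{X^{b'}}$.

{\rm(ii)} Let $J=[t_0,t']$ have bounded length, and let $u\in X^{1-b}(J)$ solve $\cL u=F\in X^{-b}(J)$. With $\Omega=\{x_1>a\}$,
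\[
\|1_Ju\|_{X^b(\Omega)}\lec\|u(t_0)\|_{L^2(x_1>a)}+\|1_JF\|_{X^{-b}(\Omega)}+\|1_Ju|_{x_1=a}\|_B .
\]
\end{lem}

\section{Modified energy and outgoing decomposition}

We argue by contradiction. In the rest of the paper, $(u,n)$ is a solution whose data satisfy \eqref{H}, $T^*<\infty$, and there are $r>0$, $\theta<1$ and $t_0\in(0,T^*)$ with
\begin{equation}\label{noconc}
\|u(t)\|_{L^2(|x-y|<r)}\le\theta\|Q\|_2\qquad(y\in\R^2,\ t_0\le t<T^*).
\end{equation}
Implicit constants may depend on these quantities and on the solution on $[0,t_0]$. Dependence on a later time $T'<T^*$ is always displayed.

\subsection{The outgoing wave}

Put $\Gamma^t_A=e^{it\Delta}\Gamma_Ae^{-it\Delta}$. This operator is bounded on every $X^{b'}$.

\begin{prop}\label{pers}
For $J=[0,T']$, $T'<T^*$ and $A\ge1$,
\[
\|1_J(\Gamma_A^tu,\Gamma_A\bn)\|_{(X^b\times\bY^b)\cap L^\infty_t(L^2\times\bH)}\lec_{T'}A^{-\alpha}.
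\]
\end{prop}

\begin{proof}
Let $F(A)$ be the same norm on a subinterval $J'$. We claim that, for a small absolute $c$ and large $A$,
\begin{equation}\label{pp}
\|1_{J'}\Gamma_A^t(nu)\|_{X^{-b}}+\|1_{J'}\Gamma_A|u|^2\|_{Y^{1/2,-b}}\lec_{T'}A^{-\alpha}+F(cA).
\end{equation}
By duality we consider $\cT$ with one factor of the form $\zeta_AP_{>A}g$. Here and below, operators acting on a Schr\"odinger factor are conjugated with $e^{it\Delta}$. Decompose the other two factors by
\begin{equation}\label{three}
1=\Gamma_{cA}+P_{\le cA}\zeta_{cA}+(1-\zeta_{cA}).
\end{equation}
Terms containing $\Gamma_{cA}$ are $O(F(cA))$ by Lemma~\ref{BH}(i). In the other terms, the frequencies $\le A/4$ of the test factor are negligible, so $K_{\max}\gtrsim A$. Unbalanced triples give $O(A^{-\alpha})$ by Lemma~\ref{unb}. For balanced triples the middle term of \eqref{three} vanishes, and what is left is negligible by Lemma~\ref{geo}(a). This proves \eqref{pp}.

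The commutator in \eqref{cut} with $\chi=\zeta_A$ is $O_{T'}(A^{-1})$ in $Y^{-3/2,-b}$. So if the asserted bound holds at the left endpoint of $J'$, then \eqref{lin} gives
\[
F(A)\le C_{T'}A^{-\alpha}+C_{T'}|J'|^{0+}F(cA).
\]
As $F$ is bounded, induction on $A$ yields $F(A)\lec_{T'}A^{-\alpha}$ when $|J'|$ is small. We start from \eqref{H} and cover $J$ by finitely many such intervals.
\end{proof}

Let $\varphi=e^{-it_0\Delta}u(t_0)$. Suppose that $\chi$ has bounded derivatives and vanishes on $\{|x|\le A\}$. Inserting $\zeta_{A'}=\Gamma_{A'}+P_{\le A'}\zeta_{A'}$, with $A'$ a small multiple of $A$, we get
\begin{equation}\label{tail}
\|P_{>K}(\chi\varphi)\|_2+\|P_{>K}(\chi\bn(t_0))\|_{\bH}\lec A^{-\alpha}\qquad(K\gtrsim A).
\end{equation}
Fix a dyadic $\kappa\le\min(1,c_0t_0)/100$ and define, for $K\ge1/\kappa$,
\[
z_K=e^{it\Delta}P_K\big((1-\zeta_{\kappa K})\varphi\big),\qquad\beta_K=\|z_K\|_2 .
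\]
By \eqref{tail}, $z_K(t_0)=P_Ku(t_0)+O(K^{-\alpha})$ in $L^2$. Hence $(\beta_K)\in\ell^2$. Using a smooth angular partition of unity, write $z_K=\sum_\nu z_K^\nu$, where $\nu\in\{\pm e_1,\pm e_2\}$ and $z_K^\nu$ has frequencies in $\{\xi\cdot\nu\ge|\xi|/2\}$.

\begin{lem}\label{out}
The following hold for $t\in[t_0,T^*]$.
\begin{enumerate}
\item[(a)] On $\{x\cdot\nu\le10\kappa K\}$, the function $z_K^\nu$ and its derivatives are $O(K^{-p})$ in $L^2_x$ for every $p$.
\item[(b)] $\|1_{[t_0,T^*]}z_{K_1}\overline{z_{K_2}}\|_{Y^{1/2,-b}}\lec K^{-\alpha}(\log2K)^{-2}$, where $K=\max(K_1,K_2)$.
\item[(c)] $\|z_K(t)\|_4\lec K^{1/2-\alpha}$.
\item[(d)] $\|P_Ku(t)-z_K(t)\|_2\lec_{T'}K^{-\alpha}$ for $t\le T'<T^*$.
\end{enumerate}
Parts {\rm(a)} and {\rm(b)} persist under multipliers with symbols of order zero.
\end{lem}

\begin{proof}
Part (a) is nonstationary phase: for $|y|\le2\kappa K$ and $\xi$ in the frequency support, $(y+2t\xi)\cdot\nu\ge20\kappa K$. Part (b) follows from Lemmas~\ref{unb} and \ref{geo}(b).

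For $A<\kappa K$, the function $P_K((\zeta_A-\zeta_{2A})\varphi)$ is $O(A^{-\alpha})$ in $L^2$ by \eqref{tail}, and it decays rapidly outside $\{|x|\le8A\}$. It is therefore $O(A^{1/2-\alpha})$ in $L^{4/3}$. Also $P_K((1-\zeta_1)\varphi)$ is $O(1)$ in $L^{4/3}$. Summation and the dispersive estimate give (c).

For (d) it suffices, by \eqref{lin}, to bound $P_K(nu)$ in $X^{-b}([t_0,T'])$ by $K^{-\alpha}$. We repeat the proof of \eqref{pp} with the test factor $P_Kg$ and $A=\kappa K$, using Proposition~\ref{pers} and Lemma~\ref{geo}(b).
\end{proof}

\subsection{The modified energy}

For a large dyadic $R$ put
\[
N=R^{1.99},\qquad M=R^2,\qquad\delta=R^{-2},\qquad s=\tfrac{99}{199}.
\]
Then $N^{1-s}=R$, $s<\alpha$ and $N^{1-\alpha}\le R^{0.997}$. The symbol $o(\cdot)$ refers to $R\to\infty$. Define
\[
z=\sum_{K\ge16R/\kappa}z_K,\qquad w=u-z,\qquad S=N^2(N^2-\Delta)^{-1}.
\]
Thus $\cL z=0$ and $\|z\|_2=o(1)$. The operator $S$ is convolution with a probability density, and $-\Delta S=N^2(1-S)$.

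Let $m=m_1(D/M)$, where $m_1$ is smooth, radial, positive and nonincreasing, equal to $1$ for $|\xi|\le2^{10}$ and to a multiple of $|\xi|^{-1/2}$ for large $|\xi|$. The quantity to be controlled is
\[
D_R(t)^2=\LR{-\Delta Sw,w}+\tfrac12\|\bn\|_R^2,\qquad
\|\bn\|_R^2=\|mn\|_2^2+\|m\LR D^{-1}n_t\|_2^2 .
\]
Note that $\|\bn\|_{\bH}\lec\|\bn\|_R\lec R\|\bn\|_{\bH}$ and
\begin{equation}\label{Dw}
\|\nabla Sw\|_2+\|\nabla P_{\le N}w\|_2+N\|(1-S)w\|_2+N\|P_{>N}w\|_2\lec D_R .
\end{equation}

\begin{lem}\label{qual}
For each fixed $T'<T^*$, $\sup_{[t_0,T']}D_R=o(R)$.
\end{lem}

\begin{proof}
By dominated convergence and compactness of the trajectory in $\mathcal H$, both $\|\bn\|_R$ and $\|\nabla P_{\le8R/\kappa}u\|_2$ are $o(R)$. By Lemma~\ref{out}(d), the rest of $w$ contributes $O_{T'}(\sum_K\min(K,N)K^{-\alpha})=O_{T'}(N^{1-\alpha})$.
\end{proof}

We now work at times where $D_R\le R$. Put $\|g\|_{(\sigma)}=\|\LR{D/M}^\sigma g\|_2$, and let $[g]$ be the norm of multiplication by $g$ with respect to $\|\cdot\|_{(3/2)}$. By duality and interpolation, $[g]$ bounds this multiplication for all $|\sigma|\le\frac32$, and $\|g\|_\infty\le[g]$. After rescaling to $M=1$, the algebra property of $H^{3/2}$ and Bernstein's inequality give
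\begin{equation}\label{mult}
[g]\lec\|P_{\le M}g\|_\infty+M\|P_{>M}g\|_{(3/2)},\qquad[P_Kg]\lec\LR{K/M}^{3/2}\|P_Kg\|_\infty .
\end{equation}
We also have
\begin{equation}\label{nsc}
\|n\|_{(-1/2)}+M^{-1}\|n_t\|_{(-3/2)}\lec D_R .
\end{equation}
Set $\mu(t)=[Sw]+[Sz]$. From \eqref{mult}, $[Sg]\lec N\|g\|_2$. Splitting $w$ at frequency $R^{3/2}$ gives $[Sw]\lec R^{3/2}$. Hence $\mu=o(N)$.

\begin{lem}\label{res}
For large $R$, the resolvent $G=(-\Delta+n+N^2)^{-1}:H^{-1/2}\to H^{3/2}$ exists, is symmetric, and satisfies
\[
N^2\|Gh\|_{(3/2)}+N[Gh]\lec\|h\|_{(-1/2)},\qquad N^2\|Gh\|_{(1/2)}\lec\|h\|_{(-3/2)} .
\]
Put $\phi=N^2Gu$ and $\phi_1=\phi-Su$. Then
\begin{equation}\label{phi1}
\|\phi_1\|_{(3/2)}\lec N^{-2}R\mu,\qquad[\phi_1]+[\phi]\lec\mu .
\end{equation}
\end{lem}

\begin{proof}
The first estimate holds for $G_0=(N^2-\Delta)^{-1}$, by \eqref{mult} and the Cauchy--Schwarz inequality. Hence $h\mapsto nG_0h$ has norm $O(R/N)$ for $\|\cdot\|_{(-1/2)}$, and $G=G_0(1+nG_0)^{-1}$ satisfies the same estimate. The second estimate is dual to the first. Finally, $\phi_1=-G(nSu)$.
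\end{proof}

Our modified energy is
\[
\cE=D_R^2+\int n\phi\,\overline{Su}\,dx .
\]
Since also $\phi_1=-G_0(n\phi)$, it can be written as
\[
\cE=N^2\LR{u-\phi,u}+2\Re\LR{u,\Delta Sz}-\LR{z,\Delta Sz}+\tfrac12\|\bn\|_R^2 .
\]
The operator $G$ commutes with $-\Delta+n$, and $\partial_tG=-Gn_tG$. Therefore
\begin{equation}\label{phit}
\partial_t\phi=-iN^2(u-\phi)-G(n_t\phi),\qquad\cL\phi=n\phi-iG(n_t\phi),
\end{equation}
and the derivative of $N^2\LR{u-\phi,u}$ is $\int n_t|\phi|^2$. Using the wave equation, we arrive at
\begin{align}
\frac{d\cE}{dt}={}&\int\big(n_t|\phi|^2-(m^2n_t)|u|^2\big)\,dx\label{E1}\\
&+2\Im\int nu\,\overline{\Delta Sz}\,dx\label{E2}\\
&+\int(m^2\LR D^{-2}n_t)(n+|u|^2)\,dx.\label{E3}
\end{align}
These computations are made for smooth solutions, with $z$ any fixed free wave in $L^2$. Their time-integrated forms pass to our solution by continuity of the flow, Lemma~\ref{BH}(i) and Lemma~\ref{res}. In particular, $\phi\in C_tH^{3/2}\cap C^1_tL^2$.

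\begin{prop}[Fixed-time comparison]\label{coer}
If $t\in[t_0,T^*)$ and $D_R(t)\le R$, then
\[
|\cE(t)-D_R(t)^2|\le\tfrac{1+\theta}2D_R(t)^2+o(R^2),
\]
uniformly in $t$.
\end{prop}

\begin{proof}
By \eqref{nsc} and \eqref{phi1}, $|\int n\phi_1\overline{Su}|\lec N^{-2}R^2\mu^2=o(R^2)$. Next, \eqref{Dw}, Sobolev's inequality and Lemma~\ref{out}(c) give
\[
\|Sw\|_4\lec R^{1/2},\qquad\|Sz\|_4\lec N^{1/2-\alpha},\qquad\||D|^{1/2}Su\|_4\lec R .
\]
Since $m^{-1}\le1+C(|\xi|/M)^{1/2}$, the fractional Leibniz rule yields
\[
\Big|\int n|Su|^2\Big|\le\|mn\|_2\big(\|Sw\|_4^2+o(R)\big).
\]
The function $Sw$ satisfies \eqref{noconc} with $\theta+o(1)$ in place of $\theta$. Choose $\chi\in C_0^\infty(\{|x|<r\})$, $0\le\chi\le1$, with $\int\chi^2/\int\chi^4$ close to $1$. Apply \eqref{GN} to $\chi(\cdot-y)Sw$ and integrate in $y$. This gives
\[
\|Sw\|_4^4\le2\big(\tfrac{1+\theta}2\big)^2\|\nabla Sw\|_2^2+C .
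\]
We conclude with $\sqrt2\,\|mn\|_2\|\nabla Sw\|_2\le D_R^2$.
\end{proof}

\section{Global solutions}

Let $J=[t_0,T']$ with $\frac12(t_0+T^*)\le T'<T^*$. Throughout this section we assume that
\begin{equation}\label{boot}
D_{R'}(t)\le\e R'\qquad\text{for all }t\in J\text{ and all dyadic }R'\ge R .
\end{equation}
Here $\e>0$ is a small constant, and $R$ is large depending on $\e$. Implicit constants do not depend on $T'$, $R$ or $\e$, and all $o(\cdot)$ terms are uniform in $T'$. Our aim is the following estimate.

\begin{prop}[Almost conservation law]\label{acl}
Under \eqref{boot}, $\int_J\mu^2\,dt\lec R^2$, and for $t\in J$,
\[
|\cE(t)-\cE(t_0)|\le o(R^2)+C\int_{t_0}^t\big(1+R^{-2}\mu^2\big)D_R^2\,dt' .
\]
\end{prop}

For $K\ge2N$, apply \eqref{Dw} at a scale $R'\sim K^{1-s}$. The corresponding remainder coincides with $w$ at frequencies above $K$. Thus, for all $K\ge1$,
\begin{equation}\label{cK}
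\|P_{>K}w\|_{L^\infty(J;L^2)}\lec c_K:=R/K+K^{-s}\lec R/\min(K,N).
\end{equation}
In norms $X^{b'}$ and $Y^{\ell,b'}$ with $|b'|<\frac12$, and in $\cT$, a factor $1_J$ is understood. The letter $I$ denotes a subinterval of $J$ of length at most $\delta$.

\subsection{Modified local well-posedness}

The spaces adapted to the time scale $\delta$ have the norms
\begin{gather*}
\|u\|_{X_\delta}=\delta^{-1/2}\|\LR{\delta(\tau+|\xi|^2)}^{4/7}\tilde u\|_2,\qquad
\|v\|_{Y_\delta}=\delta^{-1/2}\|\LR{\delta(|\tau|-|\xi|)}^{4/7}\tilde v\|_2,\\
\|F\|_{X'_\delta}=\delta^{1/2}\|\LR{\delta(\tau+|\xi|^2)}^{-3/7}\tilde F\|_2 .
\end{gather*}
The first two control $L^\infty_tL^2_x$ and the sum of $L^{1/2}$ times the $L^2$ norms of the pieces of modulation $L$. In particular, $X_\delta\subset L^4_{t,x}$. By rescaling \eqref{lin},
\[
\|u\|_{X_\delta(I)}\lec\|u(t')\|_2+\|\cL u\|_{X'_\delta(I)} ,
\]
and similarly for the wave equation. Moreover,
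\[
\|u\|_X\le\delta^{1/14}\|u\|_{X_\delta},\qquad
\|F\|_{X'_\delta}\le\min\big(\delta^{1/14}\|F\|_{X^{-3/7}},\ \delta^{1/2}\|F\|_2\big).
\]
So Lemma~\ref{BH}(i) gives
\begin{equation}\label{tri}
|\cT(1_Iv,u_1,u_2)|+\|vu_1\|_{X'_\delta}\|u_2\|_{X_\delta}\lec R^{-3/7}\|\LR D^{-1/2}v\|_{Y_\delta}\|u_1\|_{X_\delta}\|u_2\|_{X_\delta}.
\end{equation}
On a unit time interval $X\subset L^2_tL^4_x$, by interpolation with the Strichartz estimates. H\"older's inequality and scaling then give
\begin{equation}\label{lowpot}
\|vu_1\|_{X'_\delta(I)}\lec\delta^{1/2}\|v\|_{L^\infty_tL^2_x}\|u_1\|_{X_\delta}.
\end{equation}

\begin{prop}\label{mlwp}
On every $I$ we have
\begin{gather*}
\|u\|_{X_\delta(I)}\lec1,\qquad\|mn\|_{Y_\delta(I)}+\|m\LR D^{-1}n_t\|_{Y_\delta(I)}\lec\e R,\\
\|ng\|_{X'_\delta(I)}\lec\e\|g\|_{X_\delta(I)}\quad\text{for all }g .
\end{gather*}
\end{prop}

\begin{proof}
Apply \eqref{lowpot} to $P_{\le M}n$ and \eqref{tri} to $P_{>M}n$. This gives
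\[
\|ng\|_{X'_\delta(I)}\lec R^{-1}\|mn\|_{Y_\delta(I)}\|g\|_{X_\delta(I)} .
\]
Since $m\lec R\LR\xi^{-1/2}$, the source $\Delta(u_1\overline{u_2})$ contributes $O(R^{4/7})\|u_1\|_{X_\delta}\|u_2\|_{X_\delta}$ to the stated norm of $\bn$. So the Duhamel map is a contraction in the variables $(u,\bn/(\e^{1/2}R))$ on the indicated ball. Its fixed point is our solution, by uniqueness.
\end{proof}

Summing over $O(R^2)$ intervals and using \eqref{lin}, we get the crude bounds
\begin{equation}\label{crude}
\|u\|_X\lec R^2,\qquad\|\bn\|_{\bY}\lec R^3,\qquad\|u\|_{X^{4/7}(J)}\lec R^5 .
\end{equation}
They suffice for all negligible terms below.

\begin{lem}\label{hl}
Let $v$ have dyadic frequency $k\ge R$, and let $u_1$ have frequencies $|\xi|\le k/16$. Then
\begin{align*}
|\cT(v,u_1,u_2)|&\lec k^{-1}(R/k)^{1/8}\|v\|_{Y_\delta}\|u_1\|_{X_\delta}\|u_2\|_{X_\delta},\\
\|vu_1\|_{X'_\delta}&\lec R^{-1}(R/k)^{5/6}\|v\|_{Y_\delta}\|u_1\|_{X_\delta}.
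\end{align*}
\end{lem}

\begin{proof}
Normalize all norms to $1$. We may assume that $u_2$ has frequency $\sim k$. The product of any two of the factors is $O(\log(2k/R))$ in $L^2_{t,x}$. This follows from Lemma~\ref{BH}(ii), except that for $vP_{\le R}u_1$ we use $\|P_{\le R}u_1\|_{L^2_tL^\infty_x}\lec R\delta^{1/2}=1$. One factor has modulation $\gtrsim k^2$, and that part has $L^2$ norm $O(\delta^{1/2}(\delta k^2)^{-4/7})=O(k^{-1}(R/k)^{1/7})$. This proves the first estimate.

For the second, test against $g$ in the unit ball of the dual of $X'_\delta$. The part of $g$ with modulation $\ge k^2$ is $O(R^{-1}(R/k)^{6/7})$ in $L^2$. The rest is $O((k/R)^{2/7})$ in $X_\delta$, and we apply the first estimate to it.
\end{proof}

\subsection{Estimates in the exterior region}

\begin{prop}\label{ext}
For each $\nu\in\{\pm e_1,\pm e_2\}$ there is a pair $(u^\nu,\bn^\nu)$, supported in $J\times\R^2$ and equal to $(u,\bn)$ on $J\times\{x\cdot\nu>3R\}$, with
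\[
\|u^\nu\|_{X^b}+\|\bn^\nu\|_{\bY^b}\lec\e^{1/4}.
\]
\end{prop}

\begin{proof}
Take $\nu=e_1$ and $\Omega_a=\{x_1>a+t\}$. The Galilean transformation
\[
h\mapsto e^{-i(x_1/2+t/4)}h(t,x+te_1)
\]
preserves $\cL$ and the $X^{b'}$ norms, and maps $\Omega_a$ to $\{x_1>a\}$. Let $\operatorname{tr}_ah$ be the trace on $\{x_1=a\}$ of the transform of $1_Jh$.

\textbf{Step 1.} \emph{There is $a\in[R,2R]$ with $\|\operatorname{tr}_au\|_B\lec\e^{1/4}$.}

Put $K_*=R^{180}$ and write $u=z+P_{>K_*}w+P_{\le K_*}w$. By Lemma~\ref{half}(i), $z$ contributes $o(1)$. So does the second term, because interpolation between \eqref{cK} and \eqref{crude} gives
\[
\|P_{>K_*}w\|_{X^{15/28}(J)}\lec R^5K_*^{-s/16}=o(1).
\]
For the third term, Plancherel's theorem in $x_1$ yields
\begin{equation}\label{avg}
\int_\R\|\operatorname{tr}_aP_{\le K_*}w\|_B^2\,da\lec\|w\|_{X^{1/4}}^2+\|P_{\le K_*}w\|_{L^2(J;H^{1/2})}^2 .
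\end{equation}
By \eqref{Dw} and \eqref{cK}, the last term is $O(\e R+K_*^{1-2s})=O(\e R)$.

Let $f=1_Je^{-it\Delta}w$ and $\omega(h)=\|f(\cdot+h)-f\|_{L^2_{t,x}}$. By Proposition~\ref{mlwp}, on each $I$ the function $w$ differs from a free wave by $O(\e)$ in $X_\delta(I)$. Summing over overlapping intervals gives $\omega(h)^2\lec\e^2h/\delta$ for $0<h\le\delta/2$; the endpoints of $J$ add only $O(h)$. By subadditivity, $\omega(h)\lec\min(1,\e h/\delta)$ for $h\ge\delta/2$. Hence
\[
\|w\|_{X^{1/4}}^2\lec1+\int_0^\infty\omega(h)^2h^{-3/2}\,dh\lec\e^{1/2}R .
\]
Thus \eqref{avg} is $O(\e^{1/2}R)$, and we can choose $a$.

\textbf{Step 2.} For $t\in J$ put
\[
U(t)=\|1_{[t_0,t]}u\|_{X^b(\Omega_a)},\qquad V(t)=\|1_{[t_0,t]}\bn\|_{\bY^b(\Omega_a)}.
\]
These functions are continuous and vanish at $t_0$. Lemma~\ref{half}(ii), Step~1 and Lemma~\ref{BH}(i) give $U\lec\e^{1/4}+UV$. By finite speed of propagation, $n$ is determined in $\Omega_a$ by $\zeta_{R/2}\bn(t_0)$ and by the values of $u$ in $\Omega_a$. So \eqref{lin} gives $V\lec o(1)+U^2$. By continuity, $U+V\lec\e^{1/4}$ on $J$. Finally, $a+t\le3R$ for $t\in J$.
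\end{proof}

For $A\ge4R$ let $\chi_A^\nu$ be a fixed smooth function of $x\cdot\nu/A$, equal to $0$ for $x\cdot\nu\le A$ and to $1$ for $x\cdot\nu\ge2A$. Put
\[
\gamma_K=\sum_{K'\sim K}\big(\|P_{K'}u^\nu\|_X+\|P_{K'}z\|_X\big),
\]
with a sufficiently large constant in the relation $K'\sim K$. Then $\sum_K\gamma_K^2\lec1$.

\begin{lem}\label{ref}
Let $A\ge4R$ be dyadic and $\chi=\chi_A^\nu$. Then
\begin{align}
\|\chi\bn\|_{\bY^{1-b}(J)}+\|P_{\le A}(\chi w)\|_{X^b}&\lec1,\label{r0}\\
\|P_{>K}(\chi\bn)\|_{\bY^{1-b}(J)}+\|P_{>K}(\chi w)\|_X&\lec c_K&&(1\le K\le A),\label{r1}\\
\|P_K(\chi w)\|_{X^b}&\lec(K/A)^{1/4}c_A&&(K\gtrsim A),\label{r2}\\
\|P_K(\chi n)\|_Y&\lec A^{-\alpha}+c_A\gamma_K&&(K\sim A).\label{r3}
\end{align}
\end{lem}

\begin{proof}
Put $h=\chi w$ and $F=(\chi n)u^\nu$. On $J$ we have
\begin{gather}
\cL h=F+[\Delta,\chi]w,\label{eh}\\
\Box(\chi n)=\Delta(\chi|u^\nu|^2)+O(A^{-1}),\qquad\chi|u^\nu|^2=h\overline{u^\nu}+z\bar h+\chi|z|^2 ,\label{en}
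\end{gather}
where the error is measured in $Y^{-3/2,-b}$; see \eqref{cut}. Since $P_{\le A}[\Delta,\chi]$ is bounded on $L^2$, \eqref{r0} follows from \eqref{lin}.

By \eqref{cK}, $P_Kh$ is $O(c_K)$ and $P_K[\Delta,\chi]w$ is $O(\LR{K/A}c_K)$ in $L^\infty_tL^2_x$. We claim that, for $b'\in\{\frac37,b\}$,
\begin{equation}\label{split}
\|P_Kh\|_{X^{b'}}\lec\LR{K/A}^{b'}c_K+\|P_KF\|_{X^{-b}} .
\end{equation}
At modulations below $\LR{K/A}$, use the $L^2$ bound on $P_Kh$. At larger modulations, divide \eqref{eh} by the modulation and use $b+b'<1$. The jumps of $1_Jh$ at the endpoints contribute $O(c_K)$. This proves \eqref{split}. As $s>\frac37$, square summation gives
\[
\|P_{>K}h\|_X\lec c_K+\|P_{>K}F\|_{X^{-b}}\qquad(K\le A).
\]

Let $\Theta(K)$ be the left side of \eqref{r1}. We now know that $\Theta(K)\lec1$. In $F$, split $\chi n$ at frequency $cK$, with $c$ a small absolute constant. The low part produces only unbalanced triples. Lemmas~\ref{BH}(i) and \ref{unb} and Proposition~\ref{ext} give
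\begin{equation}\label{FF}
\|P_{>K}F\|_{X^{-b}}\lec K^{-\alpha}+\e^{1/4}\Theta(cK).
\end{equation}
In \eqref{en}, split $h$ in the same way and use \eqref{r0} for its low part. By Lemma~\ref{out}(b), $P_{>K}(\chi|z|^2)$ is $O(K^{-\alpha})$ in $Y^{1/2,-b}$. By \eqref{tail}, $P_{>K}(\chi\bn(t_0))$ is $O(K^{-\alpha})$ in $\bH$. Altogether
\[
\Theta(K)\lec c_K+\e^{1/4}\Theta(cK).
\]
Since $c_{cK}\le c^{-1}c_K$, induction proves \eqref{r1} for small $\e$.

Now \eqref{r2} follows from \eqref{split}, \eqref{FF} and $b-s<\frac14$. For \eqref{r3}, return to \eqref{en}. By \eqref{r0} and \eqref{r2}, the unbalanced triples in $h\overline{u^\nu}+z\bar h$ give $O(A^{-\alpha})$. The balanced ones give $O(c_A\gamma_K)$. The other terms are $O(A^{-\alpha})$ as before.
\end{proof}

\begin{lem}\label{nz}
Let $a(\xi)$ be a symbol of order zero. For $K\ge1$,
\[
\|n\,a(D)P_{>K}z\|_{X'_\delta(I)}\lec R/\min(K,N),\qquad\|n(1-S)z\|_{X'_\delta(I)}\lec R/N .
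\]
\end{lem}

\begin{proof}
We may assume $K\le N$, by absorbing a projection into $a$. Replace $z$ by its sector $z^\nu$, and let $A\sim\max(K,R)$ be dyadic with $4R\le A\le\max(\kappa K,16R)$. By Lemma~\ref{out}(a), we may replace $n$ by $\chi_A^\nu n$ with a negligible error. The frequencies of this factor above $A$ contribute $O(c_A)$, by Lemma~\ref{BH}(i) and \eqref{r1}. For those below $A$, Lemma~\ref{BH}(ii), \eqref{r0} and \eqref{r1} give
\[
\delta^{1/2}\sum_{K'\gtrsim A}\sum_{k\le A}(k/K')^{1/2}k^{1/2}c_k\lec A^{-1/2}\log R\lec R/A .
\]
This is the first estimate. Since $1-S$ has size $(K/N)^2$ at frequency $K\le N$, the second follows by summation.
\end{proof}

\subsection{Almost conservation law}

Define
\[
\phi'=Sw+\phi_1=\phi-Sz,\qquad\psi=w-\phi'=(1-S)w-\phi_1 .
\]
From $(N^2-\Delta)\phi_1=-n\phi$ and \eqref{phit},
\begin{equation}\label{psi}
\Delta\phi'=n\phi-N^2\psi,\qquad\cL\psi=n\psi+n(1-S)z+iG(n_t\phi).
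\end{equation}

\begin{lem}\label{env}
On every $I$,
\[
\|\psi\|_{X_\delta(I)}\lec R/N,\qquad\|P_{>K}w\|_{X_\delta(I)}\lec(R/K)^{5/6}\quad(K\le M).
\]
Moreover, $\|\mu\|_{L^2(J)}\lec R$ and $\|[Sz]\|_{L^2(J)}\lec R^{1/2}$.
\end{lem}

\begin{proof}
By \eqref{Dw}, \eqref{phi1} and $\mu\lec N$, we have $\|\psi(t)\|_2\lec R/N$. By Lemma~\ref{res} and \eqref{nsc}, $\|G(n_t\phi)\|_2\lec R^3/N$, so this term is $O(R/N)$ in $X'_\delta(I)$. The regularity of $\phi$ shows that $\psi\in X_\delta(I)$. The first bound now follows from \eqref{psi}, Lemma~\ref{nz} and Proposition~\ref{mlwp}.

Let $\Theta(K)=\|P_{>K}w\|_{X_\delta(I)}\lec1$, and let $4R\le K\le M$. In the equation $\cL w=nu$ write
\[
u=P_{\le cK}u+P_{>cK}w+P_{>cK}z,\qquad c=2^{-8}.
\]
Apply Lemma~\ref{hl}, Proposition~\ref{mlwp} and Lemma~\ref{nz} to the three terms in turn. We obtain
\[
\Theta(K)\lec\frac R{\min(K,N)}+\sum_{k\ge K/4}(R/k)^{5/6}\LR{k/M}^{1/2}+\e\,\Theta(cK)\lec(R/K)^{5/6}+\e\,\Theta(cK).
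\]
Induction gives the second bound.

For $R<K\le M$, Bernstein's inequality and $X_\delta\subset L^4_{t,x}$ now give
\[
\|P_Kw\|_{L^2(I;L^\infty)}\lec\delta^{1/4}K^{1/2}(R/K)^{5/6}=\delta^{1/2}R\,(R/K)^{1/3}.
\]
Also $\|P_{\le R}w\|_\infty\lec R$, and $M\|P_{>M}Sw\|_{(3/2)}\lec N\|P_{>M}w\|_2\lec R$. Summing over $K$ and $I$ and using \eqref{mult}, we get $\|[Sw]\|_{L^2(J)}\lec R$. Finally, the Strichartz estimate in $L^{8/3}_tL^8_x$ gives $\|z_K\|_{L^2(J;L^\infty)}\lec K^{1/4}$. Hence $\|[Sz]\|_{L^2(J)}\lec M^{1/4}$ by \eqref{mult}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{acl}]
We integrate \eqref{E1}--\eqref{E3} over $[t_0,t]$. The cutoff to this interval is bounded on all spaces with modulation exponent less than $\frac12$.

\textbf{\underline{Estimate of \eqref{E3}}}.
We have $\|m\LR D^{-1}|u|^2\|_2\lec(\log R)^{1/2}\|u\|_2^2$. So this term is $O(D_R^2+\log R)$.

\textbf{\underline{Estimate of \eqref{E2}}}.
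Write $u=w+z$.

(i) \emph{The contribution of $w$.} We have $\Delta Sz_K^\nu=\min(K,N)^2g_K$, where $g_K$ is obtained from $z_K^\nu$ by a multiplier of order zero. Let $\chi=\chi^\nu_{\kappa K}$. By Lemma~\ref{out}(a), $\cT(n,w,g_K)$ equals $\cT(\chi n,\chi w,g_K)$ up to a negligible error. Decompose $\chi n$ and $\chi w$ in frequency.

Among the unbalanced triples, those in which $\chi w$ has frequency $K_1\gtrsim K$ give
\[
\sum_{K_1\gtrsim K}K_1^{-\alpha}(K_1/K)^{1/4}c_K\lec K^{-\alpha}c_K ,
\]
by \eqref{r0} and \eqref{r2}. In the other unbalanced triples $\chi n$ has frequency $\sim K$, and \eqref{r0} and \eqref{r1} give the same bound. By \eqref{r2} and \eqref{r3}, the balanced triples give $(K^{-\alpha}+c_K\gamma_K)c_K\beta_K$. Since $\min(K,N)c_K\lec R$, the total is at most a constant times
\[
R\sum_K\min(K,N)K^{-\alpha}+R^2\sum_{K\ge R}\gamma_K\beta_K=o(R^2).
\]
In the last step we used the Cauchy--Schwarz inequality and $(\beta_K)\in\ell^2$.

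(ii) \emph{The contribution of $z$.} Since $z=(1-N^{-2}\Delta)Sz$,
\[
\Im(z\,\overline{\Delta Sz})=\nabla\cdot\Im(Sz\,\overline{\nabla Sz}).
\]
So we must bound $\cT(\nabla n,Sz_{K_1},\nabla Sz_{K_2})$. Let $K=\max(K_1,K_2)$. The two multipliers together have size $O(\min(K,N)^2/K)$. After splitting the factor of frequency $K$ into sectors, we may replace $n$ by $\chi_{\kappa K}^\nu n$. Only its frequencies $\lec K$ matter, and by \eqref{r0} and \eqref{r1},
\[
\sum_{k\lec K}\|\nabla P_k(\chi^\nu_{\kappa K}n)\|_{Y^b}\lec\sum_{k\lec K}kc_k\lec R\log K+K^{1-s}.
\]
By Lemma~\ref{out}(b), the total is at most a constant times
\[
\sum_{K\ge R}\frac{\min(K,N)^2}{K}K^{-\alpha}(R+K^{1-s})\lec RN^{1-\alpha}=o(R^2).
\]

\textbf{\underline{Estimate of \eqref{E1}}}.
We decompose the integrand as
\begin{align}
&\Re\Big(n_t\,Sz\,\overline{S(2u-z)}-(m^2n_t)\,z\,\overline{(2u-z)}+2n_t\phi_1\overline{Sz}\Big)\label{A}\\
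&\quad+(m^2n_t)\big(|\phi'|^2-|w|^2\big)\label{B}\\
&\quad+((1-m^2)n_t)\,|\phi'|^2 .\label{C}
\end{align}

\textbf{Case 1.} \emph{The terms \eqref{A}.} In the first two terms replace $z$, in its first occurrence, by $z^\nu$. This function is negligible on $\{x\cdot\nu\le10R\}$. The kernels of $S$ and $m^2$ are smooth and rapidly decreasing away from the origin. So we may replace $(u,\bn)$ by $(u^\nu,\bn^\nu)$, with an error $O(1)$.

In the first term, move one derivative from $n_t$ onto the other factors, where it costs at most $N$. Lemma~\ref{BH}(i) gives $O(N)$. In the second term, $m^2:Y^{-3/2,b}\to Y^b$ has norm $O(M)$, so we get $O(M\|z\|_2)=o(R^2)$. By \eqref{nsc}, \eqref{phi1} and Lemma~\ref{env}, the third term is bounded by
\[
MR\cdot N^{-2}R\int_J\mu\,[Sz]\,dt\lec R^{11/2}N^{-2}=o(R^2).
\]

\textbf{Case 2.} \emph{Low frequencies in \eqref{B}.} Let $k_0\sim R^{4/3}$ be dyadic and $q=P_{\le k_0}m^2n_t$. Then $\|q\|_2\lec k_0R$ and $\|q\|_\infty+\|\nabla q\|_2\lec k_0^2R$. We use the identity
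\[
|\phi'|^2-|w|^2=\Re\big(\phi_1\overline{(Sw+\phi')}\big)-|(1-S)w|^2-N^{-2}\big(2|\nabla Sw|^2-\Delta|Sw|^2\big).
\]
Integrating by parts once in the last term, and using \eqref{Dw} and \eqref{phi1}, we find
\[
\Big|\int q\big(|\phi'|^2-|w|^2\big)dx\Big|\lec N^{-2}\big(k_0R^2\mu^2+k_0^2R^3+k_0^2R^2\mu\big).
\]
The time integral is $O(R^{17/3}N^{-2})=o(R^2)$.

\textbf{Case 3.} \emph{High frequencies in \eqref{B}.} Here $|w|^2-|\phi'|^2=\Re(\psi\bar g)$ with $g=2w-\psi$. By Lemma~\ref{env},
\[
\|g\|_{X_\delta(I)}\lec1,\qquad\|P_{>K}g\|_{X_\delta(I)}\lec(R/K)^{5/6}\quad(K\le M).
\]
By Proposition~\ref{mlwp},
\[
\|P_km^2n_t\|_{Y_\delta(I)}\lec Rk\LR{k/M}^{-1/2},\qquad\|\LR D^{-1/2}m^2n_t\|_{Y_\delta(I)}\lec R^2 .
\]
Use a smooth partition of unity in time, subordinate to $O(R^2)$ intervals of length $\delta$. Its members are bounded multipliers on $Y_\delta$. The $O(1)$ pieces which meet an endpoint of $[t_0,t]$ contribute $O(R^{2-3/7})$, by \eqref{tri}.

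Consider any other piece. For the wave frequency $k>k_0$, split $g$ at frequency $\min(k,M)/32$. By Lemma~\ref{hl}, the low parts of $g$ contribute
\[
\sum_{k>k_0}Rk\cdot k^{-1}(R/k)^{1/8}\cdot\frac RN\lec\frac{R^2}N\,R^{-1/24}.
\]
For the high parts use \eqref{tri}, treating all $k\ge M$ as a single term. They contribute
\[
\sum_{k_0<k\le M}R^{-3/7}\cdot Rk^{1/2}\cdot\frac RN\cdot(R/k)^{5/6}\lec\frac{R^2}N\,R^{1/14-1/9}.
\]
Summing over the pieces gives $O(R^{4-1/30}N^{-1})=o(R^2)$.

\textbf{Case 4.} \emph{The term \eqref{C}.} The factor $q=(1-m^2)n_t$ has frequencies $|\xi|\ge2^{10}M$. By \eqref{psi},
\[
\phi'=P_{\le M}\phi'+g_1+g_2,\qquad g_1=\Delta^{-1}P_{>M}(n\phi),\qquad g_2=-N^2\Delta^{-1}P_{>M}\psi .
\]
By \eqref{mult} and \eqref{nsc}, $\|g_1\|_{(3/2)}\lec M^{-2}D_R\mu$ and $[g_1]\lec\mu$. So the terms containing $g_1$ satisfy
\[
\Big|\int q\,g_1\overline{(2\phi'-g_1)}\,dx\Big|\lec MD_R\cdot M^{-2}D_R\mu\cdot\mu=R^{-2}\mu^2D_R^2 .
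\]
This is the term retained in the proposition.

Since $\int q|P_{\le M}\phi'|^2=0$, it remains to treat $\cT(q,g_2,P_{\le M}\phi')$ and $\cT(q,g_2,g_2)$. On every $I$,
\[
\|\LR D^{-3/2}q\|_{Y_\delta}\lec1,\qquad\|\phi'\|_{X_\delta}\lec1,\qquad\|P_kg_2\|_{X_\delta}\lec(N/k)^2R/N .
\]
Partition the time as in Case 3. Moving one derivative from $q$ onto the other factors and using \eqref{tri}, we see that the end pieces give $O(R^{-3/7}M)$. In the same way, $\cT(q,g_2,g_2)$ gives in total
\[
O\big(R^2\cdot R^{-3/7}M(R/N)^2\big)=o(R^2).
\]
Finally, by Lemma~\ref{hl} the other pieces of $\cT(q,g_2,P_{\le M}\phi')$ give
\[
R^2\sum_{k\ge M}k^{3/2}\cdot k^{-1}(R/k)^{1/8}\cdot(N/k)^2\frac RN\lec NR^{-1/8}=o(R^2).
\]
This completes the proof of Proposition~\ref{acl}.
\end{proof}

\subsection{Proof of Theorem~\ref{conc}}

Fix $\e$ so small that the preceding results hold. Under \eqref{boot}, Lemma~\ref{qual} at time $t_0$ and Propositions~\ref{coer} and \ref{acl} give
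\[
D_R(t)^2\le o(R^2)+C\int_{t_0}^t(1+R^{-2}\mu^2)D_R^2\,dt',\qquad\int_J(1+R^{-2}\mu^2)\,dt\le C .
\]
By Gronwall's inequality, $\sup_JD_R=o(R)$ uniformly in $T'$. Hence there is $R_0$, independent of $T'$, such that \eqref{boot} with $R=R_0$ implies the same bounds with $\e/2$ in place of $\e$, for all $R'\ge R_0$.

By Lemma~\ref{qual}, the function
\[
\mathcal D(t)=\sup_{R\ge R_0}D_R(t)/R
\]
is continuous on $[t_0,T^*)$. After enlarging $R_0$, it is at most $\e/2$ on $[t_0,\frac12(t_0+T^*)]$. A continuity argument shows that $\mathcal D\le\e/2$ on all of $[t_0,T^*)$. Thus
\[
\sup_{t_0\le t<T^*}\|\bn(t)\|_{\bH}\lec\sup_{t_0\le t<T^*}D_{R_0}(t)\le R_0 ,
\]
which contradicts $T^*<\infty$. So \eqref{noconc} is impossible. This proves Theorem~\ref{conc}, and with it Theorem~\ref{main}. \qed

\appendix

\section{Proof of Lemma~\ref{half}}

Put $\sigma=\tau+\xi_2^2$. Part (i) follows from the Cauchy--Schwarz inequality in $\xi_1$ and the bound
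\[
\int_\R\LR{\sigma+\xi_1^2}^{-2b'}\,d\xi_1\lec\LR\sigma^{-1/2}\qquad(b'>\tfrac12).
\]
The same argument shows that the trace depends continuously on $a$.

For (ii), assume $a=t_0=0$. Let $F_e$ be an extension of $1_JF$ from $\Omega$ with almost minimal norm. Solve $\cL U=1_JF_e$ in the whole plane with $U(0)=1_{x_1>0}u(0)$. By \eqref{lin} and (i), the norms $\|1_JU\|_{X^b}$ and $\|1_JU|_{x_1=0}\|_B$ are bounded by the right side of (ii). Here we use that multiplication by $1_J$ is bounded on $H^{1/4}_t$, and hence on $B$.

Continue $u$ as a free wave after the end of $J$, and put
\[
W=e^{-t}1_{t\ge0}(u-U),\qquad h=W|_{x_1=0}.
\]
Then $W\in L^2(\R^3)$, and $(\cL+i)W=0$ in $\{x_1>0\}$. Taking the Fourier transform in $(t,x_2)$ and discarding the growing solution, we find
\[
\widehat W(\tau,x_1,\xi_2)=e^{-\lambda x_1}\tilde h(\tau,\xi_2),\qquad\lambda=p+iq=\sqrt{\sigma-i},\quad p>0 .
\]
The multiplier $e^{-\lambda x_1}$ is bounded and holomorphic in $\{\Im\tau<0\}$, so it is causal. We may therefore replace $h$ by $1_Jh$ without changing $W$ on $J\times\{x_1>0\}$.

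Extend $e^{-\lambda x_1}$ to the whole line as $E(x_1)=e^{-p|x_1|-iqx_1}$. We have $p^2-q^2=\sigma$ and $2pq=-1$. In the variable $y$ defined by $\xi_1=-q+py$,
\[
\widehat E(\xi_1)=\frac2{p(1+y^2)},\qquad\sigma+\xi_1^2=p^2(1+y^2)+y .
\]
Consequently
\[
\int_\R\LR{\sigma+\xi_1^2}\,|\widehat E(\xi_1)|^2\,d\xi_1\lec p+p^{-1}=p+2|q|\lec\LR\sigma^{1/2}.
\]
So $W$ has an extension from $J\times\{x_1>0\}$ whose $X^{1/2}$ norm is $O(\|1_Jh\|_B)$. Multiplication by $e^{\pm t}1_J$ is bounded on $X^b$ and on $B$. Since $u=U+e^tW$ on $J$, part (ii) follows. \qed

\begin{thebibliography}{99}
\bibitem{BHHT} I. Bejenaru, S. Herr, J. Holmer and D. Tataru, \emph{On the 2D Zakharov system with $L^2$ Schr\"odinger data}, Nonlinearity 22 (2009); arXiv:0811.3047.
\bibitem{BlC} P. Blue and J. Colliander, \emph{Global well-posedness in Sobolev space implies global existence for weighted $L^2$ initial data for $L^2$-critical NLS}, arXiv:math/0508001.
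\bibitem{BC} J. Bourgain and J. Colliander, \emph{On wellposedness of the Zakharov system}, Internat. Math. Res. Notices (1996).
\bibitem{BT} N. Burq and N. Tzvetkov, \emph{Probabilistic well-posedness for the cubic wave equation}, J. Eur. Math. Soc. 16 (2014).
\bibitem{CHT} J. Colliander, J. Holmer and N. Tzirakis, \emph{Low regularity global well-posedness for the Zakharov and Klein--Gordon--Schr\"odinger systems}, Trans. Amer. Math. Soc. 360 (2008).
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Almost conservation laws and global rough solutions to a nonlinear Schr\"odinger equation}, Math. Res. Lett. 9 (2002).
\bibitem{ET} M. B. Erdo\u gan and N. Tzirakis, \emph{The Zakharov system on the upper half-plane}, arXiv:2503.00129.
\bibitem{FPZ} D. Fang, H. Pecher and S. Zhong, \emph{Low regularity global well-posedness for the two-dimensional Zakharov system}, arXiv:0807.3400.
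\bibitem{GTV} J. Ginibre, Y. Tsutsumi and G. Velo, \emph{On the Cauchy problem for the Zakharov system}, J. Funct. Anal. 151 (1997).
\bibitem{GM} L. Glangetas and F. Merle, \emph{Existence of self-similar blow-up solutions for Zakharov equation in dimension two, I}, and \emph{Concentration properties of blow-up solutions and instability results for Zakharov equation in dimension two, II}, Comm. Math. Phys. 160 (1994).
\bibitem{HM} A. A. Himonas and D. Mantzavinos, \emph{Well-posedness of the nonlinear Schr\"odinger equation on the half-plane}, arXiv:1810.02395.
\bibitem{KMV} R. Killip, J. Murphy and M. Vi\c san, \emph{Almost sure scattering for the energy-critical NLS with radial data below $H^1(\R^4)$}, Comm. Partial Differential Equations 44 (2019).
\bibitem{KVZ} R. Killip, M. Vi\c san and X. Zhang, \emph{Low regularity conservation laws for integrable PDE}, Geom. Funct. Anal. 28 (2018).
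\bibitem{K} N. Kishimoto, \emph{Resonant decomposition and the $I$-method for the two-dimensional Zakharov system}, arXiv:1203.6376.
\bibitem{P} H. Pecher, \emph{Global rough solutions for the Zakharov system in two spatial dimensions}, arXiv:1203.2173.
\bibitem{RSZ} Y. Ran, S.-M. Sun and B.-Y. Zhang, \emph{Nonhomogeneous boundary value problems of nonlinear Schr\"odinger equations in a half plane}, arXiv:1609.05418.
\bibitem{Wa} J. Wang, \emph{Almost sharp global well-posedness and low-regularity blow-up for the two-dimensional periodic Zakharov system}, arXiv:2611.11048.
\bibitem{We} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983).
\bibitem{Z} V. E. Zakharov, \emph{Collapse of Langmuir waves}, Sov. Phys. JETP 35 (1972).
\end{thebibliography}

\end{document}
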